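# The immersion dimension of real projective space: asymptotics, and the exact value for $RP^{2^e-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that, outside a set of integers of density zero, the immersion dimension of $RP^n$ is $2n-6\alpha(n)+O(\log\log n)$. We determine the immersion dimension of $RP^{2^e-1}$ exactly for all $e\ge7$, showing that James's 1963 nonimmersion theorem is sharp. We also show that the immersion dimension of $CP^n$ is $4n-2\alpha(n)+O(\log\log n)$ for almost all $n$.

## 1. Introduction

Write $\operatorname{imm}(M)$ for the least dimension of a Euclidean space in which $M$ immerses. Write $P^n=RP^n$ and $P^n_k=P^n/P^{k-1}$, and let $\nu$ be the 2-adic valuation.

### Previous results

Milgram [M] proved that $\operatorname{imm}(P^n)\le 2n-\alpha(n)-4$ for $n\equiv7 \pmod 8$, with similar bounds for other $n$. To my knowledge, all later general immersion theorems also have the form $2n-\alpha(n)-O(1)$. In the other direction, Davis [D1] proved that
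$$\operatorname{imm}\big(P^{2(p+\alpha(p)-1)}\big)>4p-2\alpha(p).\tag{1.1}$$
This is roughly $2n-6\alpha(n)$. It has since been improved by a few dimensions [BDM, KW, D3]. So the coefficient of $\alpha(n)$ was known only to lie between 1 and 6.

The case $n=2^e-1$ is exceptional. Let $\rho(2^{4a+b})=8a+2^b$, for $0\le b\le3$, be the Hurwitz–Radon number. James [J] proved that
$$\operatorname{imm}(P^{2^e-1})\ge 2^{e+1}-1-\rho(2^e).\tag{1.2}$$
Gitler and Mahowald announced that equality holds, but Crabb and Steer found a mistake in their argument (see [DDGM, §1]). Among $e\ge7$, equality was known for $e=8,9$ [DM]. For $e\ge14$ the best upper bound was $2^{e+1}-e-7$, due to Davis, Dula, González and Mahowald [DDGM].

For complex projective space, $\operatorname{imm}(CP^n)\ge4n-2\alpha(n)$ by [SS]. For large $\alpha(n)$ the best upper bound was $4n-\alpha(n)$, or one less for odd $n$, by work of Milgram and Mukherjee (see [D2, §1]).

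### New results

Say that an interval of integers *has $s$ common ones* if there are $s$ binary places in which all its members have the digit 1.

**Theorem A.** *There is an absolute constant $C$ with the following property. If $n>7s$ and the interval $[n-7s,\,n+2s]$ has $s$ common ones, then $P^n$ immerses in $\mathbb R^{2n-6s+C}$.*

**Corollary B.** *There is an absolute constant $C'$ such that the following hold.*

1. *For $n\ge128$ let $\lambda(n)=\max\{\nu(i):|i-n|\le8\log_2n\}$. Then*
$$|\operatorname{imm}(P^n)-2n+6\alpha(n)|\le6\lambda(n)+C'.$$
2. *Outside a set of density zero,*
$$\operatorname{imm}(P^n)=2n-6\alpha(n)+O(\log\log n)=2n-(3+o(1))\log_2n.$$
3. *The bound (1.1) is sharp to within $C'$ whenever $2^{\nu(p)}\ge3\alpha(p)$.*

**Theorem C.** *For all $e\ge7$,*
$$\operatorname{imm}(P^{2^e-1})=2^{e+1}-1-\rho(2^e).$$

**Theorem D.** *If $n>2s$ and $[n-2s,\,n+s]$ has $s$ common ones, then $CP^n$ immerses in $\mathbb R^{4n-2s+3}$. Consequently $\operatorname{imm}(CP^n)=4n-2\alpha(n)+O(\log\log n)$ outside a set of density zero. If $2^{\nu(n)}\ge2\alpha(n)$, then*
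$$4n-2\alpha(n)\le\operatorname{imm}(CP^n)\le4n-2\alpha(n)+5.$$

By [FTY], the statements about $\operatorname{imm}(P^n)$ also hold for the reduced topological complexity of $P^n$. The constant $C$ comes from the nilpotence theorem, and I have not computed it.

### Method

The obstruction to an immersion is an Euler class in stable cohomotopy. In §3 we show that if the binomial coefficients in a slightly enlarged Hopf–Stiefel condition are divisible by $2^s$, then this class has Adams filtration at least $s$. In §4 we prove a vanishing theorem of slope $1/6$. Theorems A and D and Corollary B follow in §5. Theorem C is proved independently in §§6–7, using a multinomial formula for Euler classes.

The idea of cancelling obstructions by permuting the summands of a bundle comes from [DDGM], where a single transposition is used. The truncation in §3 is borrowed from synthetic spectra [P]. Section 4 uses Jeff Smith's idempotents in the equivariant manner of Kuhn and Lloyd [KL], and the thick subcategory argument of [HPS].

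## 2. Euler classes

All spectra are localized at 2. Homology has $\mathbb F_2$ coefficients unless stated otherwise. Let $H=H\mathbb F_2$, and let $I$ be the fibre of $S\to H$. A class in $\pi_*Z$ has *Adams filtration* $\ge s$ if it lifts to $I^{\wedge s}\wedge Z$.

For a finite pair $(X,A)$ and a virtual bundle $\zeta$, let $\mathcal C(X,A;\zeta)$ be the Spanier–Whitehead dual of $X^{-\zeta}/A^{-\zeta}$, and put $\omega(X,A;\zeta)=\pi_0\mathcal C(X,A;\zeta)$. These groups have products and excision. A closed submanifold $Z$ with normal bundle $\mu$ gives an isomorphism $\omega(Z;\zeta-\mu)\cong\omega(X,X-Z;\zeta)$, and hence a push-forward satisfying the projection formula. A vector bundle $\zeta$ has an Euler class $\operatorname{eu}(\zeta)\in\omega(X;\zeta)$, which is multiplicative in $\zeta$. See [CJ, Part II].

On a product of two real projective spaces, $\xi$ and $\eta$ denote the two Hopf bundles, and $\gamma=\xi\otimes\eta$. We use four standard facts.

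**(F1)** If $L$ is a real line bundle on $X$, $\dim X\le2c-2$ and $\operatorname{eu}(cL)=0$, then $cL$ has a nowhere zero section [CJ]. Localizing at 2 loses nothing, because the Euler class vanishes away from 2 by transfer from the double cover.

**(F2)** If $c-1>n$ and $c\gamma$ has a nowhere zero section on $P^n\times P^n$, then $P^n$ immerses in $\mathbb R^{c-1}$ [AGJ].

**(F3)** If $2c>3\dim M$ and there is an odd map $S(TM)\to S^{c-1}$, then $M$ immerses in $\mathbb R^c$. If $n\le2(c-b)-2$ and $c\gamma$ has a nowhere zero section on $P^n\times P^{b-1}$, then $c\xi$ has $b$ independent sections on $P^n$. Both follow from the comparison of linear and odd maps in [HH].

**(F4)** Put $m(4a+b)=8a,\,8a+1,\,8a+2,\,8a+4$ for $b=0,1,2,3$. Suppose that $H^*Z$ is free over the exterior algebra on $Sq^1$ and vanishes below degree $-d$. Then the Adams $E_2$-term of $Z$ vanishes in stem 0 and filtration $s$ whenever $m(s)>d$ [Ad].

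Applying (F4) to endomorphism spectra gives a bound due to Toda:
$$\text{for }w=2,4,8,\text{ the identity map of }P^{2i+w}_{2i+1}\text{ is killed by }2w.\tag{2.1}$$

## 3. The Adams filtration of the Euler class

**Theorem 3.1.** *Let $\mathbb K=\mathbb R$ or $\mathbb C$, and let $\zeta$ be a vector bundle of positive rank on $X=\mathbb KP^{a-1}\times\mathbb KP^{b-1}$. Suppose that $2^s$ divides $\binom ci$ whenever $i<a+s$ and $c-i<b+s$. Then $\operatorname{eu}(c\zeta)$ has Adams filtration at least $s$.*

### Two lemmas on elementary abelian groups

Let $V$ be an elementary abelian 2-group of rank $r$. A *$V$-spectrum* here means a functor from $BV$ to spectra. Let $\mathcal N_j$ be the thick subcategory generated by the $V$-spectra induced from subgroups of index at least $2^j$.

**Lemma 3.2.** *Let $M\in\mathcal N_s$. Let $N$ be a $V$-spectrum with a finite filtration having $s$ quotients, each an $H$-module with trivial action. Then every $V$-map $M\to N$ is zero on $\pi_*(-)^{hV}$.*

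*Proof.* We may assume $1\le s\le r$. Define the Dickson invariants $d_i\in R=H^*(BV)$ by
$$\prod_{\chi\in H^1(BV)}(z+\chi)=z^{2^r}+\sum_{i<r}d_iz^{2^i}.$$
They form a regular sequence. The formula shows that $d_0,\dots,d_{j-1}$ restrict to zero on every subgroup of index at least $2^j$. It also shows that their common zero set is the union of the subspaces $W\otimes\overline{\mathbb F}_2$ with $[V:W]=2^j$.

Let $N'\to N\to N''$ be the fibre sequence in which $N''$ is the top quotient. Put $K_0=\mathbb F_2\in D^b(\mathbb F_2V)$, and let $K_{i+1}$ be the fibre of multiplication by a power $d_i^{n_i}$ on $K_i$. For $i<s$, some power of $d_i$ annihilates $[M,K_i\wedge_HN'']^V_*$, since this holds for the generators of $\mathcal N_s$. We can therefore choose the $n_i$ successively so that $M\to N''$ lifts to $K_s\wedge_HN''$.

The module $\pi_*(N'')^{hV}$ is a product of shifted free $R$-modules. So $d_i^{n_i}$ acts injectively on its quotient by $d_0^{n_0},\dots,d_{i-1}^{n_{i-1}}$. By induction on $i$, this quotient is a shift of $\pi_*(K_i\wedge_HN'')^{hV}$, and $K_{i+1}\wedge_HN''\to K_i\wedge_HN''$ is zero on $\pi_*(-)^{hV}$.

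Thus $M\to N''$ factors through a map $M\to M'=K_{s-1}\wedge_HN''$ that is zero on $\pi_*(-)^{hV}$. The support variety of $K_{s-1}$ is the zero set of $d_0,\dots,d_{s-2}$. This is also the support of $\bigoplus\mathbb F_2[V/W]$, summed over $[V:W]=2^{s-1}$. For a 2-group, objects of the bounded derived category with the same support generate the same thick subcategory [BCR, CI]. Hence $M'\in\mathcal N_{s-1}$.

The fibre $M''$ of $M\to M'$ lies in $\mathcal N_{s-1}$. Every class in $\pi_*M^{hV}$ lifts to $\pi_*(M'')^{hV}$, and $M''\to N$ lifts to $N'$. Induction on $s$ finishes the proof. ∎

Write $c=\sum2^t$ as a sum of distinct powers of 2. Let $V_t=(\mathbb Z/2)^t$, and let $V=\prod V_t$ act by translations on the $c$-element set $\coprod V_t$.

**Lemma 3.3.** *The stabilizer of an $i$-element subset has index at least $2^{\nu\binom ci}$ in $V$.*

*Proof.* Suppose the subset meets $V_t$ in $i_t$ elements. Its stabilizer is a product $\prod W_t$, where $|W_t|$ divides $\gcd(i_t,2^t)$. Hence $\nu\binom{2^t}{i_t}\le\log_2[V_t:W_t]$. Now use the identity
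$$\binom ci\cdot\frac{i!}{\prod i_t!}\cdot\frac{(c-i)!}{\prod(2^t-i_t)!}=\frac{c!}{\prod(2^t)!}\cdot\prod\binom{2^t}{i_t},$$
in which $c!/\prod(2^t)!$ is odd. ∎

### A truncation

Fix $s\ge1$. For a spectrum $Z$ put
$$L^\bullet(Z)=\tau_{[0,s-1]}\big(H^{\wedge(\bullet+1)}\wedge Z\big),\qquad L(Z)=\operatorname{Tot}L^\bullet(Z).$$
This construction has four properties.

**(L1)** The space $\operatorname{Map}(L^\bullet Y,L^\bullet Z)$ has no homotopy in degrees $\ge s$, because it is a limit of spaces with that property.

**(L2)** $L$ preserves finite wedges, and it preserves cofibre sequences that are short exact in homology. Indeed such a sequence is short exact on homotopy groups in each cosimplicial degree.

**(L3)** The Postnikov filtration gives $L(Z)$ a filtration with $s$ quotients. Each is a shift of the totalization of a cosimplicial $\mathbb F_2$-vector space that depends functorially on the comodule $H_*Z$. So a group action on $Z$ that is trivial on $H_*Z$ induces the trivial action on these $H$-modules.

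**(L4)** If $x:S\to Z$ sends the unit $1\in\pi_0L(S)$ to zero in $\pi_0L(Z)$, then $x$ has Adams filtration $\ge s$. Indeed the image of $x$ in $\operatorname{Tot}(H^{\wedge(\bullet+1)}\wedge Z)$ then lifts to $\operatorname{Tot}\tau_{\ge s}$. Since $\operatorname{Tot}_{s-1}\tau_{\ge s}$ is 1-connective, $x$ vanishes in $\operatorname{Tot}_{s-1}(H^{\wedge(\bullet+1)}\wedge Z)=Z/(I^{\wedge s}\wedge Z)$.

### Proof of Theorem 3.1

Let $V$ permute the factors of $X^c$ as above. The product cells of $X^c$ are indexed by sequences $((i_1,j_1),\dots,(i_c,j_c))$ of $\mathbb K$-dimensions. Let $X_s$ be the subcomplex given by
$$\sum i_r<a+s,\qquad\sum j_r<b+s.$$
Let $A_s\subset X_s$ consist of the cells with some $(i_r,j_r)=(0,0)$. Put
$$Y=\mathcal C(X_s,A_s;\zeta^{\times c}),\qquad T=\mathcal C(X;c\zeta).$$
The group $V$ acts on $T$ by permuting the copies of $\zeta$. This action is trivial on homology.

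The class $\operatorname{eu}(\zeta)$ vanishes at the base point. The $c$-th external power of a lift to $\omega(X,*;\zeta)$ gives a $V$-map $\theta:S\to Y$.

The stabilizer of a cell of $X_s-A_s$ preserves the set $\{r:i_r>0\}$. This set has fewer than $a+s$ elements, and its complement has fewer than $b+s$. By Lemma 3.3 the stabilizer has index at least $2^s$. The mod 2 cellular differentials vanish, so (L2) applies to the skeletal filtration and gives $L(Y)\in\mathcal N_s$.

Let $E$ be the $s$-skeleton of $EV$. Apply cellular approximation to the diagonal $E\times\mathbb KP^{a-1}\to(\mathbb KP^{a-1})^c$, whose source is a free $V$-complex. Do the same for $\mathbb KP^{b-1}$. This deforms the diagonal $E\times X\to X^c$ equivariantly into $X_s$. Pulling back gives a $V$-map
$$f:E\to\operatorname{Map}(Y,T)$$
with $f(p)\circ\theta=\operatorname{eu}(c\zeta)$ for $p\in E$.

By (L1) and obstruction theory, the induced $V$-map $E\to\operatorname{Map}(L^\bullet Y,L^\bullet T)$ extends over $EV$. So $L(f(p))$ underlies a map of $V$-spectra $L(Y)\to L(T)$. By (L3) and Lemma 3.2, this map kills the homotopy fixed point $L(\theta)(1)$. The theorem follows from (L4). ∎

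## 4. A vanishing theorem of slope 1/6

Let $G=\{\pm1\}^2$. Regard $\xi,\eta,\gamma$ as its nontrivial characters, and put $\sigma=\xi+\eta+\gamma$.

**Theorem 4.1.** *There are integers $t,C_0\ge0$ such that, for every virtual representation $W$ of dimension $-d\le0$, the zero-section map*
$$\pi_0(S^{W-t\sigma})_{hG}\to\pi_0(S^W)_{hG}$$
*kills all elements of Adams filtration at least $d/6+C_0$.*

*Proof.* We work with finite 2-local genuine $G$-spectra, including retracts. Let $\mathcal T$ be the class of those $F$ for which there are constants $r,C$ such that
$$\pi_0\big(I^{\wedge(s+r)}\wedge(F\wedge S^W)_{hG}\big)\to\pi_0\big(I^{\wedge s}\wedge(F\wedge S^W)_{hG}\big)$$
is zero for all $W$ and all $s\ge\max(0,C-\dim W/6)$.

This class is closed under retracts and under smashing with virtual representation spheres. A diagram chase shows that it is closed under extensions, with the constants $r$ adding. Every orbit of $G$ is a product of unit spheres of characters, so representation spheres generate all finite $G$-spectra. Hence $\mathcal T$ is a thick ideal.

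*Step 1: a test spectrum.* Let $X$ be the cube of the projective space of $\mathbb R[G]^2$. Then $X=(P^7)^3$, and $X^G$ is the cube of a disjoint union of four circles. Both have total mod 2 Betti number $512$, and the integral homology of $X^G$ is free.

Let $k=\binom{513}2$. All hook lengths of the partition $(512,511,\dots,1)$ are odd, so its Young symmetrizer gives an idempotent $\varepsilon\in\mathbb Z_{(2)}[\Sigma_k]$. For a free $\mathbb Z_{(2)}$-module $U$, the summand $\varepsilon U^{\otimes k}$ is rationally a Schur module. It is therefore nonzero exactly when $\operatorname{rank}U\ge512$. By reduction, the same holds over $\mathbb F_2$.

Put $F=\varepsilon\,\Sigma^\infty(X^k)_+$. Its geometric fixed point spectrum is $\Phi^GF=\varepsilon\,\Sigma^\infty((X^G)^k)_+$. This has free, nonzero $\mathbb Z_{(2)}$-homology, so it is rationally nontrivial.

*Step 2: $F\in\mathcal T$.* Let $B$ be either of the exterior sub-Hopf algebras $E[P^0_1]$ and $E[P^0_2,P^1_2]$ of the Steenrod algebra. The top class of $B$ acts nontrivially on $H^*X$, because
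$$Sq^1x_1=x_1^2,\qquad Sq(0,3)(x_1x_2x_3)=x_1^4x_2^4x_3^4.$$
So $H^*X\cong U\oplus B$ as a $B$-module, up to a shift of the free summand, with $\dim U<512$. Then $(H^*X)^{\otimes k}$ splits $\Sigma_k$-equivariantly into $U^{\otimes k}$ and a free $B$-module. Since $\varepsilon$ kills $U^{\otimes k}$, the module $H^*F$ is $B$-free.

Thus the Margolis homology of $H^*F$ vanishes for every $P^i_j$ with $i<j$ of degree less than 7. By the Anderson–Davis theorem [AD], there is a constant $C$ such that the Adams $E_2$-term of $F$ vanishes in stem $m$ and filtration $s\ge m/6+C$.

The Borel construction $(X^k)_{hG}$ is an iterated projective bundle over $BG$, so the Leray–Hirsch theorem applies. Pass to the summand defined by $\varepsilon$ and use the Thom isomorphism. This shows that $H^*((F\wedge S^W)_{hG})$ is free over $H^*BG$, with indecomposables $\Sigma^{\dim W}H^*F$.

Filter this module by powers of the augmentation ideal of $H^*BG$. As Steenrod modules, the quotients are sums of copies of $\Sigma^iH^*F$ with $i\ge\dim W$. Hence the $E_2$-term of $Z=(F\wedge S^W)_{hG}$ vanishes in stem 0 for $s\ge C-\dim W/6$.

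For such $s$, the image of $\pi_0(I^{\wedge(s+1)}\wedge Z)$ in $\pi_0(I^{\wedge s}\wedge Z)$ consists of elements of infinite Adams filtration. These are zero, since $I^{\wedge s}\wedge Z$ is bounded below and of finite type. So $F\in\mathcal T$.

*Step 3: a factorization.* Let $S\to Q$ be the cofibre of the evaluation map $DF\wedge F\to S$. The spectrum $\Phi^GF$ is finite and rationally nontrivial, so $S\to\Phi^GQ$ is zero in $K(n)$-homology for all $0\le n\le\infty$. By the nilpotence theorem [HS, Theorem 3], $S\to\Phi^G(Q^{\wedge m})$ is null for some $m$. Now
$$\pi_0\Phi^G(Q^{\wedge m})=\operatorname{colim}_t\,[S^{-t\sigma},Q^{\wedge m}]^G.$$
So for some $t$, the map $S^{-t\sigma}\to S$ factors through the fibre of $S\to Q^{\wedge m}$. This fibre is a finite extension of the spectra $DF\wedge F\wedge Q^{\wedge i}$, so it lies in $\mathcal T$. Smashing the factorization with $S^W$ and taking homotopy orbits proves the theorem. ∎

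## 5. Proofs of Theorems A and D and Corollary B

We use Kummer's theorem in the following form: if $i$ and $j$ have $s$ common ones, then $2^s$ divides $\binom{i+j}i$.

**Proof of Theorem A.** Take $t$ and $C_0$ from Theorem 4.1, with $C_0\ge t$, and put $C=6C_0+1$. If $s\le C_0$, use Whitney's theorem. Otherwise put
$$d=6(s-C_0),\quad c=2n+2-d,\quad X=P^n\times P^n,\quad X'=P^{n+t}\times P^{n+t}.$$
If $i+j=c-t$ and $i,j\le n+t+s$, then $i$ and $j$ lie in $[n-7s,n+2s]$. By Theorem 3.1, the class $\operatorname{eu}((c-t)\gamma)$ on $X'$ has Adams filtration at least $s$.

Let $W=c\gamma-(n+1)(\xi+\eta)+2$, which has dimension $2-d$. Atiyah duality gives
$$\mathcal C(X;c\gamma)=X^W,\qquad\mathcal C(X';(c-t)\gamma)=(X')^{W-t\sigma}.$$
Restriction followed by multiplication by $\operatorname{eu}(t\gamma)$ is a map $(X')^{W-t\sigma}\to X^W$. It carries $\operatorname{eu}((c-t)\gamma)$ to $\operatorname{eu}(c\gamma)$. Its composite with $X^W\to(X')^W$ is the zero-section map, because $X$ is the transverse zero set of a section of $t\xi+t\eta$.

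By Theorem 4.1, $\operatorname{eu}(c\gamma)$ therefore maps to zero in $\pi_0(S^W)_{hG}$. The cofibre of $X^W\to(S^W)_{hG}$ has cells only in dimensions at least $n+3-d\ge2$. So $\operatorname{eu}(c\gamma)=0$ on $X$. By (F1) and (F2), $P^n$ immerses in $\mathbb R^{c-1}=\mathbb R^{2n-6s+C}$. ∎

**Proof of Corollary B.** (1) All integers within $8\log_2n$ of $n$ have the same binary digits in the places above $\lambda(n)$. Let $s$ be the number of ones among these digits. Then $\alpha(n)-\lambda(n)-1\le s\le\alpha(n)$, and Theorem A gives the upper bound.

For the lower bound, let $p$ be maximal with $2(p+\alpha(p)-1)\le n$. Since $\alpha(p+1)\le\alpha(p)+1$, we have $n-2\alpha(p)-2<2p\le n$. So $2p$ is within $8\log_2n$ of $n$, and $\alpha(p)\le s+\lambda(n)+1$. By (1.1),
$$\operatorname{imm}(P^n)>2n-6\alpha(p)-4\ge2n-6\alpha(n)-6\lambda(n)-10.$$

(2) The number of $n\le x$ with $\lambda(n)\ge j$ is $O(2^{-j}x\log x)$. Hence $\lambda(n)\le2\log_2\log_2n$ for almost all $n$. Also $\alpha(n)\sim\frac12\log_2n$ for almost all $n$.

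(3) Put $s=\alpha(p)-1$ and $n=2p+2s$. The members of $[2p-5s,\,2p+4s]$ share all the ones of $2p$ except the lowest. Theorem A gives $\operatorname{imm}(P^n)\le4p-2\alpha(p)+C+2$. ∎

**Proof of Theorem D.** We may assume $s\ge1$. Put $c=2n-s+1$. Let $\zeta=\operatorname{Hom}(L_1,L_2)$ on $CP^n\times CP^n$, where $L_1,L_2$ are the tautological bundles. If $i+j=c$ and $i,j\le n+s$, then $i,j\in[n-2s,n+s]$. So $\operatorname{eu}(c\zeta)$ has Adams filtration at least $s$.

Let $X$ be the real projectivization of $TCP^n$, with tautological line bundle $L$. A point of $X$ is a pair of orthogonal complex lines $(L_1,L_2)$ together with a real line in $\operatorname{Hom}(L_1,L_2)$. Hence $\zeta$ pulls back to $2L$, and $\operatorname{eu}((2c+1)L)$ has Adams filtration at least $s$.

The cohomology of $X^{-(2c+1)L}$ has a basis $hx^iU$ with $0\le i<2n$. Here $h$ runs over a basis of $H^*CP^n$, $x=w_1(L)$, and $U$ is the Thom class. Since $Sq^1(hx^{2i}U)=hx^{2i+1}U$, this module and its dual are free over $E[Sq^1]$.

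The bottom cell of $\mathcal C(X;(2c+1)L)$ has dimension $4-2s$, and $m(s)\ge2s-2$. By (F4) the Euler class vanishes. By (F1) and (F3), $CP^n$ immerses in $\mathbb R^{2c+1}$. The remaining assertions follow as in Corollary B, using the lower bound of [SS]. ∎

## 6. A multinomial formula for Euler classes

Fix a block length $\ell\in\{8,16\}$. A *staircase* is a nonincreasing function $J:\mathbb N\to\mathbb N$ that is eventually zero. With $P^{-1}=\emptyset$, put
$$A(J)=\bigcup_{k\ge0}P^{\ell k+\ell-1}\times P^{J(k)-1}.$$
Let $B$ be a product of two large projective spaces containing $A(J)$. A lift of an Euler class to $\omega(B,A(J))$ comes from a null-homotopy on $A(J)$, so it extends when $B$ is enlarged.

Let $c=\ell K$. Let $j$ be a staircase with $j(0)=c$, $j(K)=0$, and $j(k-1)\ge j(k)+2$ for $1\le k\le K$. Suppose that $\theta\in\omega(B,A(j);c\gamma)$ lifts $\operatorname{eu}(c\gamma)$. Restricting $\theta$ to $P^{\ell k+\ell-1}\times P^{j(k)}$ and applying the Thom isomorphism gives its *coefficients*
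$$t_k\in\omega\big(P^{\ell-1};(c-\ell k)\xi-j(k)\big),\qquad0\le k\le K.$$
Each $t_k$ extends over $P^{\ell-1}\times P^1$. The monodromy of the twisting around $P^1$ acts by $(-1)^{c-j(k)}$. Therefore
$$2t_k=0\quad\text{if }j(k)\text{ is odd}.\tag{6.1}$$

Now let $q\ge1$ with $128\mid qc$, and let $J$ be another staircase. For $\mathbf k=(k_1,\dots,k_q)\in\{0,\dots,K\}^q$, write
$$k=|\mathbf k|=\sum k_r,\qquad j(\mathbf k)=\sum j(k_r),\qquad w(\mathbf k)=J(k)-j(\mathbf k).$$
The sets
$$O_k=(P^{\ell k+\ell-1}-P^{\ell k-1})\times(P^{J(k)-1}-P^{J(k+1)-1})$$
are disjoint and open in $A(J)$.

**Lemma 6.1.** *Assume that $J(k)-J(k+1)\ge9$ whenever $w(\mathbf k)>0$. Assume also one of the following conditions.*

* *(S) For all $\mathbf k$ with $J(k+1)>0$, we have $j(\mathbf k)>J(k+1)$.*
* *(S′) All values of $j$ and $J$ are even, and $j(\mathbf k)\ge J(k+1)$ for all $\mathbf k$.*

*Then $\operatorname{eu}(qc\gamma)|_{A(J)}$ is the sum of the images of classes $\kappa_{\mathbf k}\in\omega(A(J),A(J)-O_k;qc\gamma)$ with these properties.*

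(a) *$\kappa_{\mathbf k}$ is unchanged by permuting the entries of $\mathbf k$. It is zero if $w(\mathbf k)\le0$.*

(b) *If $0<w(\mathbf k)\le w\le9$, then $\kappa_{\mathbf k}$ lies in the image of the stable homotopy group*
$$\big[P^{\ell k+\ell-1}_{\ell k}\wedge P^{J(k)-1}_{J(k)-w},\,S^{qc}\big].$$

(c) *If $w(\mathbf k)=1$, then $\kappa_{\mathbf k}=i_*(t_{k_1}\cdots t_{k_q})$, where $i:P^{\ell-1}\times\mathrm{pt}\to O_k$ is the coordinate inclusion. If $j(\mathbf k)$ is even, then $2i_*=0$. If it is odd, then $2t_{k_1}\cdots t_{k_q}=0$. In particular $2\kappa_{\mathbf k}=0$.*

(d) *Suppose that $J(0)=qc$ and that the sum of the $\kappa_{\mathbf k}$ over every $\Sigma_q$-orbit is zero. Then $\operatorname{eu}(qc\gamma)$ has a lift to $\omega(B,A(J);qc\gamma)$ with zeroth coefficient $\pm t_0^q$.*

*Proof.* Let $Z_k\subset B$ be defined by the vanishing of the first $\ell k$ coordinates in the first factor and the first $j(k)$ coordinates in the second. Put $Z=\bigcup_{k=0}^KZ_k$. The inclusion $A(j)\subset B-Z$ is a homotopy equivalence, by Mayer–Vietoris over the rectangles. So $\theta$ is a class with support in $Z$.

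Let $f=(f_1,\dots,f_q)$, where each $f_r$ maps $B$ to a much larger such product and is given by a pair of injective linear maps. Require the first map of each pair to be complex linear. In case (S′), require this of the second map too.

The product $\Theta_f=\prod f_r^*\theta$ lifts $\operatorname{eu}(qc\gamma)$. It has support in the union of the sets
$$\bigcap_rf_r^{-1}Z_{k_r}=P(U_{\mathbf k})\times P(V_{\mathbf k}).$$
Here $U_{\mathbf k}$ and $V_{\mathbf k}$ are linear subspaces, cut out by $\ell k$ and $j(\mathbf k)$ real equations respectively. Let $\mathcal U$ be the set of $f$ such that
$$U_{\mathbf k}\cap\mathbb R^{\ell k}=0\quad\text{and}\quad V_{\mathbf k}\cap\mathbb R^{J(k+1)}=0\qquad\text{for all }\mathbf k.$$
Each nontrivial condition asks that a matrix of independent variables be injective. The matrix is either complex with at least as many rows as columns, or real with more rows than columns. So each condition fails in real codimension at least 2, and $\mathcal U$ is connected. It is also invariant under permuting the $f_r$.

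For $f\in\mathcal U$, the compact set $(P(U_{\mathbf k})\times P(V_{\mathbf k}))\cap A(J)$ lies in $O_k$. These sets are pairwise disjoint. To see this, suppose $\mathbf k\ne\mathbf k'$ have the same sum $k$. Their entrywise maximum has sum greater than $k$, so $U_{\mathbf k}\cap U_{\mathbf k'}\cap\mathbb R^{\ell k+\ell}=0$.

By excision, $\Theta_f|_{A(J)}$ is thus a sum of local contributions $\kappa_{\mathbf k}$. The same decomposition holds along paths in $\mathcal U$, so $\kappa_{\mathbf k}$ does not depend on $f$. Permuting the $f_r$ permutes the labels $\mathbf k$. It also permutes the copies of $c\gamma$, by an automorphism that is isotopic to the identity because $c$ is even. This proves the symmetry in (a).

Now take $f$ generic, so that $V_{\mathbf k}\cap\mathbb R^{j(\mathbf k)}=0$. If $w(\mathbf k)\le0$, the support of $\kappa_{\mathbf k}$ is empty, which completes (a). In the situation of (b), the support lies in
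$$(P^{\ell k+\ell-1}-P^{\ell k-1})\times(P^{J(k)-1}-P^{J(k)-w-1}).$$
This set is homotopy equivalent to $P^{\ell-1}\times P^{w-1}$, on which $128\gamma$ is trivial. Its one-point compactification is the smash product in (b). This proves (b).

If $w(\mathbf k)=1$, the support is a transverse intersection $P^{\ell-1}\times\mathrm{pt}$. Near it, $f_r^*\theta$ is supported on the single submanifold $f_r^{-1}Z_{k_r}$, with coefficient $t_{k_r}$. The linear identifications in the first variable are complex, hence isotopic to the standard ones. Those in the second variable are standard up to sign. So $\kappa_{\mathbf k}=\pm i_*(t_{k_1}\cdots t_{k_q})$.

If $j(\mathbf k)$ is odd, (6.1) shows that the product is killed by 2. If $j(\mathbf k)=J(k)-1$ is even, then $i_*$ factors through the map induced by the collapse $P^{J(k)-1}_{J(k)-2}\to S^{J(k)-1}$, which has order 2. This proves (c).

For (d), the support of a generic $\Theta_f$ misses $R=P^{\ell-1}\times P^{qc-1}$. So $\Theta_f$ defines a class in $\omega(B,R;qc\gamma)$. Its zeroth coefficient is $\pm t_0^q$, by the same transverse calculation. Its restriction to $(A(J),R)$ is the sum of the images of the $\kappa_{\mathbf k}$ with $\mathbf k\ne0$, which vanishes. Hence it lifts to $(B,A(J))$. ∎

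When $q$ is a power of 2, we use two facts about the $\Sigma_q$-orbit of $\mathbf k$. Its size is even unless all entries are equal. Its size is divisible by $q$ if some entry has odd multiplicity, and in particular if $k$ is odd.

## 7. Proof of Theorem C

### The starting point

**Lemma 7.1.** *The class $\operatorname{eu}(128\gamma)$ vanishes on $\bigcup_{k=0}^7P^{16k+15}\times P^{127-16k}$.*

*Proof.* Octonion multiplication shows that $\operatorname{eu}(8\gamma)$ vanishes on $P^7\times P^7$. Apply Lemma 6.1 in case (S′), with $\ell=c=8$, $q=16$, and $J(k)=128-16\lfloor k/2\rfloor$ for $k\le16$.

For even $k$ we have $w(\mathbf k)=0$. For odd $k$ we have $w(\mathbf k)=8$, and the orbit size is divisible by 16. So it suffices to show that 16 kills the group in (b), with $w=9$.

Write $J=J(k)$. Since $16\mid J$ and $\rho(16)=9$, there is a stable splitting $P^{J-1}_{J-9}\simeq P^{J-2}_{J-9}\vee S^{J-1}$. The first summand is handled by (2.1). For the second, note that stably $P^{8k+7}_{8k}\simeq\Sigma^{8k}(S^0\vee P^6\vee S^7)$, and that $8k+J-1=135$. The remaining group is
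$$\pi_7(S)\oplus[\Sigma^7P^6,S]\oplus\pi_{14}(S).$$
Here $\pi_7(S)=\mathbb Z/16$ and $\pi_{14}(S)=(\mathbb Z/2)^2$, and 16 kills the identity of $P^6$ by (F4). ∎

From now on $\ell=16$. Fix a lift of $\operatorname{eu}(128\gamma)$ given by Lemma 7.1, and call its coefficients $\tau_0,\dots,\tau_8$. Since $w_{128}(128\gamma)=x^{128}+y^{128}$, the class $\tau_0$ has odd degree at a point, while $\tau_1,\dots,\tau_7$ have even degree.

**Lemma 7.2.** *The classes $\tau_1^8,\dots,\tau_7^8$ are divisible by 2. If $\phi\in\omega(P^{15};0)$ has odd degree, then $\phi^8\equiv1\pmod2$.*

*Proof.* A class of even degree has Adams filtration at least 1. The twisting of $\tau_k^8$ is a multiple of $128(\xi-1)$, so it is trivial. Also $\phi^8\equiv1+(\phi-1)^8 \pmod 2$. It therefore suffices to show that elements of $\omega(P^{15};0)$ of filtration at least 8 are divisible by 2.

This is clear on the summand $\pi_0S$. By (F4), the $E_2$-term of $DP^{14}$ vanishes in stem 0 and filtration $\ge8$. So that part of the $E_2$-term of $DP^{15}$ comes from the 15-stem of the sphere. There the only class of filtration $\ge8$ is $h_0^7h_4$, which detects 16 times a generator of the image of $J$. ∎

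### The staircases

For $e\ge7$ put $D_e=\rho(2^e)$ and $K_e=2^{e-4}$. For $k\in\mathbb Z$, with $\nu(0)=\infty$, define
$$\psi_e(k)=\max\{0,\ \min(D_e-18,\ D_e-16-8\nu(k))\},$$
$$h_e(k)=\min_{i\ge0}\big(6i+\psi_e(k-i)\big).$$

**Lemma 7.3.**

1. *The function $h_e$ is subadditive, and $h_e(k+1)\le h_e(k)+6$. It vanishes when $8\nu(k)\ge D_e-16$. Its values are even if $D_e$ is even.*
2. *If $e\ge10$, then $h_e(K_e-1)=D_e-18$.*
3. *Let $f\ge7$ with $f\equiv3\pmod4$, and let $e=f+r$ with $1\le r\le4$. Then $h_e(k)\le h_f(k)+2^{r-1}$ and $h_e(2k)\le2h_f(k)$.*

*Proof.* (1) The function $\psi_e$ is nonnegative and nonincreasing in $\nu(k)$, so it is subadditive. Hence so is $h_e$. The other claims are immediate.

(2) We have $\psi_e(K_e-l)=\psi_e(l)$, so we must minimize $6(l-1)+\psi_e(l)$ over $l\ge1$. The value at $l=1$ is $D_e-18$, and other odd $l$ give more. For even $l$, use $6l-4\ge8\nu(l)$.

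(3) It suffices to prove both inequalities for $\psi$. The first follows from $D_e=D_f+2^{r-1}$. For the second, $\psi_e(2k)\le\max\{0,D_f-16-8\nu(k)\}$. For even $k$ this equals $\psi_f(k)$. For odd $k$ it equals $D_f-16$, which is at most $2\psi_f(k)$ because $D_f=16$ or $D_f\ge24$. ∎

Put $g_7=0$. For $e\ge10$ put $g_e(0)=g_e(K_e)=0$, and $g_e(k)=h_e(k)+1$ for $0<k<K_e$. In all cases $g_e\ge h_e$. Define staircases by
$$j_e(k)=2^e-16k+g_e(k),\qquad0\le k\le K_e.$$
Consecutive values differ by at least 9.

**Proposition 7.4.** *For $e=7$ and for all $e\ge10$, the class $\operatorname{eu}(2^e\gamma)$ has a lift to $\omega(B,A(j_e);2^e\gamma)$ with zeroth coefficient $\pm\tau_0^{2^{e-7}}$.*

*Proof.* The case $e=7$ is Lemma 7.1. For $e\ge10$, write $e=f+r$ as in Lemma 7.3(3), and use induction. Apply Lemma 6.1 with $j=j_f$, $J=j_e$ and $q=2^r$. Condition (S) holds because
$$g_e(k+1)\le h_f(k)+15<16+\sum_ig_f(k_i).$$
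By (d), it suffices to show that all orbit sums vanish. We may assume $0<k<K_e$, so that
$$w(\mathbf k)=h_e(k)+1-\sum_ig_f(k_i).$$

First observe that $q\kappa_{\mathbf k}=0$ whenever $w(\mathbf k)\le q/2$. For $r=1$ this is (c). For $r\ge2$, the number $D_e$ is even, so $J(k)$ is odd, and the claim follows from (b) and (2.1).

Suppose $f=7$, so that $q=8$ or $16$.

* If $k$ is odd, then $w(\mathbf k)\le D_e-17<q/2$, and the orbit size is divisible by $q$.
* If $k$ is even, then $w(\mathbf k)=1$. Either the orbit size is even, or all entries equal some $k_1\in\{1,\dots,7\}$. In the latter case $j(\mathbf k)$ is even, and $\kappa_{\mathbf k}=i_*(\tau_{k_1}^q)=0$ by Lemma 7.2 and (c).

Suppose $f\ge11$. Call an entry *interior* if it is neither $0$ nor $K_f$.

* If no entry is interior, then $K_f\mid k$. So $h_e(k)=0$ and $w(\mathbf k)=1$, and the orbit size is even.
* If some entry is interior and all multiplicities are even, then $\sum g_f(k_i)\ge2h_f(k/2)+2\ge h_e(k)+2$. So $w(\mathbf k)<0$.
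* If some entry is interior and some multiplicity is odd, then $w(\mathbf k)\le h_e(k)-h_f(k)\le q/2$, and the orbit size is divisible by $q$.

In every case the orbit sum is zero. ∎

### The last dimension

By (1.2), only the upper bound in Theorem C needs proof. The cases $e=8,9$ are in [DM], as quoted in [DDGM, §1]. So let $e=7$ or $e\ge10$, and write $N=2^e$, $D=D_e$, $K=K_e$.

The stable normal bundle of $P^{N-1}$ is $uN\xi$ for a suitable odd $u>0$. Put $b=(u-1)N+D$. We show that for every odd $u>0$,
$$\operatorname{eu}(uN\gamma)=0\quad\text{on }P^{N-1}\times P^{b-1}.\tag{7.1}$$
By (F1) and (F3), the stable normal bundle then has geometric dimension at most $N-D$. Hirsch's theorem gives an immersion in $\mathbb R^{2N-1-D}$, as required. For $u=1$, (7.1) holds by the Hurwitz–Radon theorem.

Apply Lemma 6.1 to the lift in Proposition 7.4, with $q=u$. Take $J(k)=b$ for $k<K$ and $J(k)=0$ otherwise. If $e=7$, then (S) holds and every $w(\mathbf k)\le0$, which proves (7.1).

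Let $e\ge10$. Suppose $\mathbf k$ has sum $K-l$ with $l\ge1$, and has $m$ nonzero entries. By Lemma 7.3,
$$j(\mathbf k)-b\ \ge\ 16l-D+h_e(K-l)+m\ \ge\ 10l-12+m.$$
So (S) holds. The only tuples with $w(\mathbf k)>0$ are the permutations of $(K-1,0,\dots,0)$, and these have $w(\mathbf k)=1$. Hence
$$\operatorname{eu}(uN\gamma)=u\cdot i_*(t_{K-1}t_0^{u-1}).\tag{7.2}$$

Factor $i$ through linear inclusions
$$P^{15}\times\mathrm{pt}\xrightarrow{\ i'\ }Q=P^{D-1}\times P^{D-1}\longrightarrow P^{N-1}\times P^{b-1}.$$
For $u=1$, the complement of $Q$ is homotopy equivalent to $P^{N-D-1}\times P^{D-1}$, which has dimension $N-2$. So the push-forward from $Q$ is injective, and the case $u=1$ of (7.1) and (7.2) gives $i'_*t_{K-1}=0$.

A module structure on $\mathbb R^N$ over the Clifford algebra $Cl_{D-1}$ trivializes $N\xi$ over $P^{D-1}$. It therefore defines a unit $v\in\omega(Q;N\gamma-N\eta)$. By the projection formula,
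$$i'_*(t_{K-1}v^{u-1})=0.\tag{7.3}$$

The algebra $Cl_{16}$ has a unique irreducible module, of dimension 256. So on $P^{15}$ we may write $v=v_0^{N/256}$ for a unit $v_0$. Then on $P^{15}$,
$$t_0^2v^{-2}=(\tau_0^2v_0^{-1})^{N/128}.$$
Since $8\mid N/128$, this is congruent to 1 modulo 2, by Lemma 7.2. As $u-1$ is even, $v^{u-1}=t_0^{u-1}(1+2\phi)$ on $P^{15}$ for some $\phi$.

By Lemma 6.1(c), $i_*(2\phi\,t_{K-1}t_0^{u-1})=0$. So $i_*(t_{K-1}t_0^{u-1})=i_*(t_{K-1}v^{u-1})$, which vanishes by (7.3). This proves (7.1), and with it Theorem C. ∎
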